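\documentclass[12pt,a4paper]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\im}{\mathrm{Im\,}}
\newcommand{\re}{\mathrm{Re\,}}
\newcommand{\id}{\mathrm{id}}
\newtheorem{mainthm}{\sc Theorem}
\newtheorem*{cor*}{\sc Corollary}
\newtheorem{prop}{\sc Proposition}[section]
\newtheorem{lem}[prop]{\sc Lemma}
\newtheorem{rem}[prop]{\sc Remark}

\title{Squeezing the Hilbert ball with bounded derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A ball in an infinite dimensional separable Hilbert space can be mapped into any smaller concentric ball by a Hamiltonian diffeomorphism with bounded derivatives of every order, supported arbitrarily close to the shell between the two spheres. It can also be mapped there by a polynomial symplectomorphism with polynomial inverse. This answers a question of Abbondandolo. We deduce that the open ball is symplectomorphic to the whole space, and that the Eliashberg--Gromov theorem fails in infinite dimensions.
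\end{abstract}

\section*{Introduction}

Let $\HH:=\ell^2(\N,\C)$, where $\N=\{1,2,\dots\}$. The Hermitian product $\langle z,w\rangle_{\C}=\sum_j z_j\bar w_j$ provides a real inner product $\langle\cdot,\cdot\rangle:=\re\langle\cdot,\cdot\rangle_{\C}$ and a symplectic form $\omega_0:=\im\langle\cdot,\cdot\rangle_{\C}$. We write
\[
B_r:=\{z\in\HH \mid \|z\|<r\} \qquad\mbox{and}\qquad Z_r:=\{z\in\HH\mid |z_1|<r\}.
\]
With $\C^n$ in place of $\HH$, Gromov \cite{gro85} proved that a symplectic image of $B_R$ fits into $Z_r$ only when $R\leq r$.

In infinite dimensions, the same conclusion is known for several classes of maps. Kuksin \cite{kuk95} obtained it for compact perturbations of linear flows; see also \cite{rig19}. Finite dimensional approximation gives it for various Hamiltonian PDEs, among them the cubic Schr\"odinger equation \cite{bou94,kvz19} and the KdV equation \cite{ckstt05}. Pseudoholomorphic curves give it under additional regularity hypotheses \cite{st16,cic21} or for short times \cite{fab15}. Abbondandolo and Majer \cite{am15} proved it when the image of the ball is convex and the first three derivatives of the map and of its inverse are bounded.

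Abbondandolo \cite{abb26} recently showed that some hypothesis is needed. For $0<r<R$, he found a smooth global symplectomorphism of $\HH$ taking $B_R$ to a bounded subset of $Z_r$. His map is an infinite composition and is not uniformly continuous on $B_r$, and he asks whether non-squeezing is restored by requiring all derivatives to be bounded on bounded sets.

\medskip

We show that it is not, and that the cylinder may even be replaced by a ball. Call a Hamiltonian $H:[0,1]\times\HH\to\R$ \emph{regular} if it is smooth, its support is bounded, and each of its derivatives is bounded. Its flow $\phi_H^t$ then consists of global symplectomorphisms. By the variational equations and Gronwall's lemma, each derivative of positive order of $\phi_H^t$ and of its inverse is bounded on all of $\HH$.

\begin{mainthm}
\label{t:main}
Let $0<r'<r<R<R'$. There is a regular Hamiltonian $H$, vanishing outside the shell $\{r'<\|z\|<R'\}$, such that
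\[
\phi_H^1(B_R)\subset B_r\subset Z_r.
\]
\end{mainthm}

The shell is as small as it can be. If $R'=R$ then the flow preserves $B_R$, and if $r'=r$ then it preserves $B_r$. If one gives up bounded support, the map can be taken to be algebraic. By a \emph{polynomial} map between real Hilbert spaces we mean a finite sum of maps $z\mapsto T(z,\dots,z)$, with $T$ bounded and multilinear.

\begin{mainthm}
\label{t:poly}
Let $0<r<R$. There is a symplectomorphism $\varphi:\HH\to\HH$ such that $\varphi$ and $\varphi^{-1}$ are polynomial and $\varphi(B_R)\subset B_r$.
\end{mainthm}

The control on the support in Theorem \ref{t:main} has two consequences. The first strengthens the symplectic embedding of $\HH$ onto an open subset of $Z_r$ described in \cite{abb26}.

\begin{cor*}
For every $r>0$ there is a symplectomorphism from $\HH$ onto $B_r$ all of whose derivatives are bounded on bounded sets.
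\end{cor*}

The second concerns the theorem of Eliashberg \cite{eli87} and Gromov \cite{gro86}, by which a diffeomorphism of $\C^n$ that is a locally uniform limit of symplectomorphisms is symplectic.

\begin{mainthm}
\label{t:c0}
There is a sequence of time-one maps of regular Hamiltonians which converges, uniformly on bounded sets, to a linear automorphism of $\HH$ that does not preserve $\omega_0$.
\end{mainthm}

Let us explain how Theorem \ref{t:main} is proved. By scaling and iteration, it is enough to shrink the unit ball by some factor smaller than one. As in \cite{abb26}, we start with a translation followed by a norm-preserving symplectomorphism $\psi$. Our $\psi$ pushes almost the whole sphere close to a subspace of infinite codimension. Near such a subspace the norm can be decreased by an infinite dimensional version of second harmonic generation \cite{abdp62}, a flow which converts $x$ into a multiple of $x\otimes x$.

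The construction of $\psi$ rests on the following observation. Consider complex subspaces $V\subset E$, a ball of radius $\sqrt b$ in $E\oplus K$, and a Lipschitz map which preserves the norm of the $E$-component. A point of the ball can end up with a $V$-component of norm close to $\sqrt b$ only if it starts close to the sphere of radius $\sqrt b$ in $E$. To gain a definite amount, it therefore suffices to move this one sphere into $V^\perp$, equivariantly with respect to the circle action on $E$. In finite dimensions the Borsuk--Ulam theorem forbids this. In $\ell^2$ it is done by a cubic version of the Hilbert hotel, in which each triple of rooms $(j,k,l)$ is sent to room $2^j3^k5^l$. This is an explicit equivariant relative of the Lipschitz contractibility of infinite dimensional spheres, due to Nowak \cite{now79} and to Benyamini and Sternfeld \cite{bs83}. The resulting homotopy is not symplectic, and we store its defect in $K$ by means of a high tensor power, in the spirit of the Nash twisting used in Gromov's theory of symplectic immersions \cite{gro86}. Only finitely many flows are composed, which is why the derivatives stay bounded.

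\section{Setting and first consequences}
\label{s:setting}

Our signs agree with those of \cite{abb26}: the Hamiltonian vector field is given by $\omega_0(X_H,\cdot)=dH$, that is, $X_H=i\nabla H$. Subspaces of $\HH$ are closed and complex, direct sums are orthogonal, and tensor products are complex Hilbert tensor products. The orthogonal projection of $z$ to a subspace $V$ is denoted by $z_V$, the unit sphere of $V$ by $S(V)$, and $S:=S(\HH)$. Along a trajectory of $H$ we have
\begin{equation}
\label{e:noether}
\frac{d}{dt}\|z_V\|^2=2\langle z_V,i\nabla H_t(z)\rangle=-2\,dH_t(z)[iz_V].
\end{equation}
In particular, $\|z_V\|$ is conserved if $H$ is invariant under multiplication of $z_V$ by $e^{i\theta}$.

To keep track of derivatives, we call a map between real Hilbert spaces \emph{elementary} if it is a finite sum
\[
z\longmapsto\sum_j f_j(P(z))\,Q_j(z),
\]
where the $Q_j$ are polynomial maps, $P$ is a polynomial map into some $\R^k$, and $f_j\in C^\infty(\R^k)$. A real valued elementary map is the same as a smooth function of finitely many real polynomials. Sums and bounded multilinear products of elementary maps are elementary, and hence so are their compositions. Each derivative of an elementary map is bounded on bounded sets. A time-dependent map is called elementary if it is elementary in $(t,z)$, and then so is its time derivative. Thus an elementary Hamiltonian with bounded support in $z$ is regular.

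For $c>0$ we fix a function $f_c\in C^\infty(\R)$ with $f_c(s)=s^{-1/2}$ for $s\geq c^2$, and set
\[
\nu_c(z):=f_c(\|z\|^2)\,z.
\]
This elementary map commutes with unitary operators and equals $z/\|z\|$ for $\|z\|\geq c$.

The \emph{concatenation} of Hamiltonians $H^1,\dots,H^k$ is $\sum_j s_j'(t)H^j(s_j(t),z)$, where $s_j:\R\to[0,1]$ is smooth, equals $0$ for $t\leq\frac{j-1}{k}$, and equals $1$ for $t\geq\frac jk$. It runs the $k$ flows one after the other, and it is elementary if the $H^j$ are.

All the results of the Introduction come from the next statement.

\begin{prop}
\label{p:main}
For every $\epsilon>0$ there are $\vartheta\in(0,1)$ and an elementary Hamiltonian $H$, vanishing outside $\{\frac14<\|z\|<1+\epsilon\}$, such that $\phi_H^1(B_1)\subset B_\vartheta$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:main}]
Apply the proposition with $1+\epsilon=R'/R$. The Hamiltonian $\rho^2H(t,z/\rho)$ has time-one map $\rho\,\phi_H^1(z/\rho)$, which sends $B_\rho$ into $B_{\vartheta\rho}$. Concatenate these Hamiltonians for $\rho=R,\vartheta R,\dots,\vartheta^{k-1}R$, where $\vartheta^kR\leq r$. This gives:
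\begin{itemize}
\item[$(*)$] For $0<r<R<R'$ there is an elementary Hamiltonian, vanishing on some ball around the origin and outside $B_{R'}$, whose time-one map sends $B_R$ into $B_r$.
\end{itemize}
Let $G$ be such a Hamiltonian, vanishing on $B_\eta$ with $0<\eta<r'$. Applying $(*)$ to the radii $\eta<r'<r$, we get a time-one map $\chi$ which is the identity outside $B_r$ and sends $B_{r'}$ into $B_\eta$. The Hamiltonian $G_t\circ\chi$ is regular and vanishes outside $\{r'<\|z\|<R'\}$. Its time-one map $\chi^{-1}\circ\phi_G^1\circ\chi$ sends $B_R$ into $B_r$, because $\chi$ preserves both of these balls.
\end{proof}

\begin{proof}[Proof of the Corollary]
Let $(r_n)$ be a strictly increasing sequence of positive numbers tending to $r$, and set $\Psi_0:=\id$. Inductively, use Theorem \ref{t:main} to choose a time-one map $\varphi_n$ which is the identity on $B_{r_n}$ and sends the bounded set $\Psi_{n-1}(B_n)$ into $B_{r_{n+1}}$, and put $\Psi_n:=\varphi_n\circ\Psi_{n-1}$. The open set $U_n:=\Psi_n^{-1}(B_{r_{n+1}})$ contains $B_n$, and $\Psi_k=\Psi_n$ on $U_n$ for all $k\geq n$. Hence the sets $U_n$ increase and exhaust $\HH$, and $\Psi:=\lim\Psi_n$ maps $U_n$ symplectomorphically onto $B_{r_{n+1}}$. So $\Psi$ is a symplectomorphism from $\HH$ onto $B_r$. On $B_n$ it has the same derivatives as $\Psi_n$.
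\end{proof}

\begin{rem}
{\rm By \cite[Theorem 1]{am15}, the image of $B_R$ in Theorems \ref{t:main} and \ref{t:poly} is never convex. Our results show that convexity cannot be removed from that theorem, and that the capacity of convex sets defined in \cite{am15} has no monotone extension to all bounded sets which is invariant under regular Hamiltonian flows.}
\end{rem}

\begin{rem}
{\rm For $R'=2R$, the map in $(*)$ is a composition of $O(1+\log (R/r))$ rescaled copies of one fixed map. Therefore it and its inverse have Lipschitz constants at most $C(R/r)^\gamma$, for absolute constants $C$ and $\gamma$. Comparing diameters shows that the constant of the inverse is at least $R/r$. We do not know the best exponent.}
\end{rem}

\begin{rem}
{\rm The suspension of \cite[Remark 1.4]{abb26}, applied to the Hamiltonian of Theorem \ref{t:main}, produces an autonomous Hamiltonian whose time-one map sends a ball of radius $R$ into a cylinder of radius $r$. The formula given there shows that its derivatives of positive order are bounded.}
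\end{rem}

\section{Three building blocks}

In this section and the next we prove Proposition \ref{p:main}. We fix a splitting $\HH=F\oplus W$ into infinite dimensional subspaces and set
\[
S_b:=\{z\in S\mid \|z_W\|^2\leq b\},\qquad 0<b<1.
\]
We begin with the cubic hotel. Let $E:=\ell^2(\N,\C)$, with standard basis $(e_n)$, and let $V\subset E$ be the subspace spanned by the $e_n$ with $n$ odd.

\begin{lem}
\label{l:hotel}
There is an elementary map $h:\R\times E\to E$ such that $h_t(e^{i\theta}x)=e^{i\theta}h_t(x)$ for all $t,\theta,x$, and such that for $x\in S(E)$ and $t\in[0,1]$,
\[
\|h_t(x)\|=1,\qquad h_0(x)=x,\qquad h_1(x)\perp V.
\]
\end{lem}

\begin{proof}
The cubic polynomial
\[
T(x):=\sum_{j,k,l\geq1}x_jx_k\bar x_l\,e_{2^j3^k5^l}
\]
satisfies $\|T(x)\|=\|x\|^3$, $T(e^{i\theta}x)=e^{i\theta}T(x)$, and $T(x)\perp V$. Let $\Pi_n$ be the projector onto the first $n$ coordinates, with $\Pi_0=0$. Since $2^j3^k5^l$ exceeds each of $j,k,l$, we have
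\[
\|\Pi_nT(x)\|\leq\|\Pi_{n-1}x\|^3.
\]
Given $x\in S(E)$, take the least $n$ with $\|\Pi_nx\|^2\geq\frac12$. Then
\[
\|x+T(x)\|\geq\|\Pi_nx\|-\|\Pi_nT(x)\|\geq2^{-1/2}-2^{-3/2}=2^{-3/2}.
\]
On a segment joining two unit vectors the norm is smallest at the midpoint. Hence $\|(1-t)x+tT(x)\|\geq2^{-5/2}>\frac16$ for $t\in[0,1]$, and we can take
\[
h_t(x):=\nu_{1/6}\bigl((1-t)x+tT(x)\bigr).\qedhere
\]
\end{proof}

We call an elementary Hamiltonian $H$ \emph{conical} if it is invariant under $z\mapsto e^{i\theta}z$ and satisfies $H_t(z)=\|z\|^2H_t(z/\|z\|)$ for $\|z\|\geq\frac12$. By \eqref{e:noether} its flow preserves the norm. Since $X_H$ is Lipschitz on balls, the flow exists for $t\in[0,1]$ and is Lipschitz on balls. Its time-one map $\psi$ is called a \emph{conical map}, and it satisfies
\begin{equation}
\label{e:cone}
\psi(\rho z)=\rho\,\psi(z)\qquad\forall z\in S,\ \rho>\tfrac12.
\end{equation}
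By concatenation, compositions of conical maps are conical. Every unitary operator is conical, since it equals $e^{iA}$ with $A$ bounded and self-adjoint, and is thus generated by $\frac12\langle Az,z\rangle$.

The second building block extends an isotopy of a submanifold to a conical flow. We use the one-form $\lambda_z(v):=\omega_0(z,v)$, with the same notation on every complex Hilbert space.

\begin{lem}
\label{l:extension}
Let a torus act unitarily on a Hilbert space $X$ and on $\HH$, in such a way that its action on $\HH$ includes all the maps $z\mapsto e^{i\theta}z$. Let $M\subset X$ be a submanifold. Let $\iota:\R\times X\to\HH$ and $\pi:\HH\to X$ be elementary equivariant maps such that, for $t\in[0,1]$:
\begin{enumerate}[(a)]
\item $\iota_t(M)\subset S$, and the one-form $(\iota_t|_M)^*\lambda$ does not depend on $t$;
\item $\pi$ maps a neighborhood of $\iota_t(M)$ in $\HH$ into $M$, and $\pi\circ\iota_t=\id$ on $M$.
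\end{enumerate}
Then there is a torus-invariant conical Hamiltonian $H$ such that $\phi_H^t\circ\iota_0=\iota_t$ on $M$ for all $t\in[0,1]$.
\end{lem}

\begin{proof}
Write $\dot\iota_t:=\partial_t\iota_t$ and define
\[
\Gamma_t(p,z):=\omega_0\bigl(\dot\iota_t(p),z-\tfrac12\iota_t(p)\bigr),\qquad G_t(z):=\Gamma_t(\pi(z),z),
\]
and $H_t(z):=\|z\|^2G_t(\nu_{1/2}(z))$. The Hamiltonian $H$ is elementary, torus-invariant, and conical.

Let $p\in M$ and $z=\iota_t(p)$. For $v\in T_pM$, assumption (a) gives
\[
\partial_p\Gamma_t(p,z)[v]=\tfrac12\omega_0(d\dot\iota_t[v],\iota_t)-\tfrac12\omega_0(\dot\iota_t,d\iota_t[v])=-\tfrac12\,\partial_t\bigl(\omega_0(\iota_t,d\iota_t[v])\bigr)=0.
\]
By (b), $\pi(z)=p$ and $d\pi(z)$ takes values in $T_pM$. Therefore
\[
dG_t(z)=\omega_0(\dot\iota_t(p),\cdot).
\]
In particular $dG_t(z)[z]=2G_t(z)$. Since $\|z\|=1$, we obtain
\[
dH_t(z)=dG_t(z)+\bigl(2G_t(z)-dG_t(z)[z]\bigr)\langle z,\cdot\rangle=\omega_0(\dot\iota_t(p),\cdot).
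\]
This says that $t\mapsto\iota_t(p)$ is a trajectory of $H$.
\end{proof}

The last building block decreases the norm near $F$ by a fixed amount, while increasing it elsewhere as little as we please.

\begin{lem}
\label{l:harmonic}
For every $\delta>0$ there are $a\in(0,1)$ and an elementary autonomous Hamiltonian with complete flow $\sigma_t$ such that, whenever $\frac9{10}\leq\|z\|\leq\frac{11}{10}$:
\begin{enumerate}[(a)]
\item $\frac12\|z\|^2\leq\|\sigma_t(z)\|^2\leq\|z\|^2+\delta$ for all $t\in[0,1]$;
\item if $z/\|z\|\in S_a$, then $\|\sigma_1(z)\|^2\leq\frac9{10}$.
\end{enumerate}
\end{lem}

\begin{proof}
In this proof we identify $W$ unitarily with $F\otimes F$ and write $z=(x,\xi)\in F\oplus W$. Define real cubic polynomials $u,v$ by
\[
u+iv:=\langle x\otimes x,\xi\rangle_{\C}.
\]
Let $g:\R\to[0,1]$ be smooth, with $g=0$ on $(-\infty,-\delta/4]$ and $g=1$ on $[0,\infty)$. For $\mu>0$ set
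\[
H:=\mu\,g(u)\arctan(v/\mu).
\]
This function is invariant under $(x,\xi)\mapsto(e^{i\theta}x,e^{2i\theta}\xi)$, so $\|x\|^2+2\|\xi\|^2$ is conserved, by \eqref{e:noether}. Hence the flow is complete, changes $\|z\|^2$ by a factor of at most two, and is Lipschitz on bounded sets for $t\in[0,1]$. The trajectories in the statement stay in $B_2$, where $|v|\leq8$.

Multiplying $z$ by $e^{i\theta}$ multiplies $u+iv$ by $e^{i\theta}$, so $du[iz]=-v$ and $dv[iz]=u$. By \eqref{e:noether},
\[
\frac{d}{dt}\|z\|^2=-\frac{2u\,g(u)}{1+v^2/\mu^2}+2\mu\,v\,g'(u)\arctan(v/\mu)\leq\frac\delta2+8\pi\mu\|g'\|_\infty.
\]
We fix $\mu$ so small that the right-hand side is at most $\delta$. This proves (a).

Let $e\in S(F)$, and consider a point $(\alpha e,\beta\,e\otimes e)$ with $\alpha,\beta\geq0$. There $v=0$ and $u=\alpha^2\beta\geq0$, so
\[
X_H=i\nabla v=(-2\alpha\beta\,e,\ \alpha^2\,e\otimes e).
\]
The trajectory starting at $(\rho e,0)$, $\rho>0$, is therefore given by
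\[
\alpha(t)=\frac{\rho}{\cosh(\sqrt2\rho t)},\qquad\beta(t)=\frac{\rho}{\sqrt2}\tanh(\sqrt2\rho t).
\]
For $\frac9{10}\leq\rho\leq\frac{11}{10}$ we have $\tanh(\sqrt2\rho)>\tanh1>\frac34$, and hence
\[
\|\sigma_1(\rho e,0)\|^2=\rho^2\Bigl(1-\tfrac12\tanh^2(\sqrt2\rho)\Bigr)\leq\frac{121}{100}\cdot\frac{23}{32}<\frac{87}{100}.
\]
If $\|z\|=\rho$ and $z/\rho\in S_a$, then $z$ is within distance $\rho\sqrt{2a}$ of a point $(\rho e,0)$. Since $\sigma_1$ is Lipschitz on $B_2$, (b) holds for small $a$.
\end{proof}

\section{Construction of the squeezing map}

We first move a product of two spheres off the subspace $V$.

\begin{lem}
\label{l:displace}
Let $0<b<1$. There are infinite dimensional subspaces $V\subset E\subset W$ and a conical map $\Phi$ which preserves $\|z_E\|$ and satisfies $\Phi(z)_V=0$ for all $z$ in
\[
M_b:=\{\sqrt b\,x+\sqrt{1-b}\,f\mid x\in S(E),\ f\in S(F)\}.
\]
\end{lem}

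\begin{proof}
Choose $m\in\N$ so large that there is $\theta_*\in(0,\frac\pi2)$ with
\begin{equation}
\label{e:angle}
(1-b)\,\frac{m+1}{2}\,\sin^2\theta_*=b.
\end{equation}
Let $E$, $V$, and $h$ be as in Lemma \ref{l:hotel}. Set $D:=E\otimes E$ and $K:=(D\oplus D^{\otimes m})\otimes F$, and identify $W$ unitarily with $E\oplus K$. The polynomial map
\[
\Theta:D\to D\oplus D^{\otimes m},\qquad\Theta(y):=\tfrac1{\sqrt2}\,(y,y^{\otimes m}),
\]
takes unit vectors to unit vectors. Define $J_{\theta,t}:E\times F\to\HH=E\oplus K\oplus F$ by
\[
J_{\theta,t}(x,f):=\Bigl(\sqrt b\,h_t(x),\ \sqrt{1-b}\,\sin\theta\;\Theta\bigl(x\otimes\overline{h_t(x)}\bigr)\otimes f,\ \sqrt{1-b}\,\cos\theta\;f\Bigr),
\]
where the bar denotes conjugation of the coordinates. This map is elementary in $(\theta,t,x,f)$, and for $t\in[0,1]$ it sends $M:=S(E)\times S(F)$ into $S$. It is equivariant for the following actions of the two-torus: the first circle multiplies the $E$-component by a unimodular scalar, and the second circle multiplies all the other components by a unimodular scalar.

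Let us compute the pull-back of $\lambda$ to $M$. If $y$ and $y'$ are maps into unit spheres, then
\[
(y\otimes y')^*\lambda=y^*\lambda+y'^*\lambda,\qquad\bar y^*\lambda=-y^*\lambda,\qquad(cy)^*\lambda=c^2y^*\lambda\quad(c\in\R).
\]
Moreover, $\lambda$ is additive on direct sums. Thus $(\Theta\circ y)^*\lambda=\frac{m+1}2\,y^*\lambda$. Denote by $\alpha_t$ and $\beta$ the pull-backs of $\lambda$ to $M$ under $(x,f)\mapsto h_t(x)$ and $(x,f)\mapsto f$. Then
\begin{equation}
\label{e:pullback}
(J_{\theta,t}|_M)^*\lambda=b\,\alpha_t+(1-b)\,\beta+(1-b)\,\frac{m+1}2\,\sin^2\theta\;(\alpha_0-\alpha_t).
\end{equation}
This equals $b\,\alpha_0+(1-b)\beta$ if $t=0$, and also if $\theta=\theta_*$, by \eqref{e:angle}. So both families
\[
\iota^1_t:=J_{t\theta_*,0}\qquad\mbox{and}\qquad\iota^2_t:=J_{\theta_*,t}
\]
satisfy assumption (a) of Lemma \ref{l:extension}.

For assumption (b), let $k(z)\in E\otimes E\otimes F$ be the component of $z$ in the summand $D\otimes F$ of $K$. Using coordinates with respect to an orthonormal basis of $F$, define $C:\HH\to E$ by
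\[
C(z)_j:=\sum_{l,n}k(z)_{jln}\,(z_E)_l\,\overline{(z_F)_n}.
\]
By the Cauchy--Schwarz inequality, $C$ is a cubic polynomial map. It is equivariant under the first circle and invariant under the second. For $(x,f)\in M$ and $t\in[0,1]$,
\[
C\bigl(\iota^2_t(x,f)\bigr)=\kappa\,x,\qquad\kappa:=\sqrt{b/2}\,(1-b)\sin\theta_*\cos\theta_*>0.
\]
Fix $0<c<\min\{\kappa,\sqrt b,\sqrt{1-b}\cos\theta_*\}$. The elementary equivariant maps
\[
\pi^1(z):=\bigl(\nu_c(z_E),\nu_c(z_F)\bigr),\qquad\pi^2(z):=\bigl(\nu_c(C(z)),\nu_c(z_F)\bigr)
\]
satisfy (b) for $\iota^1$ and $\iota^2$, respectively. Indeed, near the images of $M$ the arguments of $\nu_c$ have norm larger than $c$.

Let $\Phi^1$ and $\Phi^2$ be the time-one maps given by Lemma \ref{l:extension}, and set $\Phi:=\Phi^2\circ\Phi^1$. By torus invariance and \eqref{e:noether}, $\Phi$ preserves $\|z_E\|$. Since $\iota^1_1=\iota^2_0$, it maps $J_{0,0}(M)=M_b$ onto $J_{\theta_*,1}(M)$. The latter set is orthogonal to $V$, because $h_1(x)\perp V$.
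\end{proof}

The conservation of $\|z_E\|$ turns this into a uniform gain.

\begin{lem}
\label{l:gain}
For every $b\in(0,1)$ there are $0<\eta<\min\{b,1-b\}$ and a conical map which sends $S_{b+\eta}$ into $S_{b-\eta}$.
\end{lem}

\begin{proof}
Let $V$, $E$, $\Phi$ be as in Lemma \ref{l:displace}, write $W=E\oplus K$, and let $L$ be a Lipschitz constant of $\Phi$ on $S$. Choose $0<\eta<\min\{b,1-b\}$ with $4L^2\eta\leq b-\eta$. We claim that
\begin{equation}
\label{e:gain}
\|\Phi(z)_V\|^2\leq b-\eta\qquad\forall z\in S_{b+\eta}.
\end{equation}
If $\|z_E\|^2\leq b-\eta$, this follows from $\|\Phi(z)_V\|\leq\|\Phi(z)_E\|=\|z_E\|$. Otherwise,
\[
\bigl|\|z_E\|^2-b\bigr|\leq\eta,\qquad\|z_K\|^2\leq2\eta,\qquad\bigl|\|z_F\|^2-(1-b)\bigr|\leq\eta.
\]
Discard $z_K$ and rescale $z_E$ and $z_F$ to obtain a point $z^*\in M_b$. The inequality $|\sqrt s-\sqrt{s'}|^2\leq|s-s'|$ gives $\|z-z^*\|^2\leq4\eta$. Since $\Phi(z^*)_V=0$, we get $\|\Phi(z)_V\|^2\leq4L^2\eta$, which proves \eqref{e:gain}.

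Both $V$ and $W$ have infinite dimension and infinite codimension, so some unitary operator $U$ maps $V$ onto $W$. Then $\|(Uz)_W\|=\|z_V\|$ for all $z$, and $U\circ\Phi$ is the required map.
\end{proof}

\begin{lem}
\label{l:psi}
For all $a,b\in(0,1)$ there is a conical map $\psi$ with $\psi(S_b)\subset S_a$.
\end{lem}

\begin{proof}
Let $b_*\leq b$ be the infimum of all $b'\in(0,1)$ such that some conical map sends $S_b$ into $S_{b'}$. Suppose that $b_*>0$, and let $\eta$ be given by Lemma \ref{l:gain} for $b_*$. We can send $S_b$ into $S_{b_*+\eta}$ and then into $S_{b_*-\eta}$, contrary to the definition of $b_*$. So $b_*=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:main}]
Let $d:=\min\{\frac1{20},\frac\epsilon4\}$. Take $\sigma_t$ and $a$ from Lemma \ref{l:harmonic} with $\delta=d^2$, and then $\psi$ from Lemma \ref{l:psi} with this $a$ and with $b=1-d^2/8$. Let $e\in S(F)$, and let $\tau(z):=z+2de$ be the translation generated by $\omega_0(2de,z)$. The map
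\[
\varphi:=\sigma_1\circ\psi\circ\tau
\]
is generated by a concatenation $G$ of three elementary Hamiltonians. We claim that
\begin{equation}
\label{e:sphere}
\|\varphi(z)\|^2\leq1-d^2\qquad\forall z\in S.
\end{equation}
Put $z':=\tau(z)$. Then $\|\psi(z')\|=\|z'\|\in[1-2d,1+2d]$, so Lemma \ref{l:harmonic} applies to $\psi(z')$. If $\|z'_F\|\leq d/2$, then $\|z_F\|\geq3d/2$ and
\[
\|z'\|^2=1-\|z_F\|^2+\|z'_F\|^2\leq1-2d^2,
\]
so \eqref{e:sphere} follows from Lemma \ref{l:harmonic} (a). If $\|z'_F\|>d/2$, then $z'/\|z'\|\in S_b$, because $\|z'\|^2\leq2$. By \eqref{e:cone} we have $\psi(z')/\|z'\|\in S_a$, and Lemma \ref{l:harmonic} (b) gives $\|\varphi(z)\|^2\leq\frac9{10}\leq1-d^2$. This proves \eqref{e:sphere}.

By Lemma \ref{l:harmonic} (a), along any trajectory of $G$ starting on $S$ the square of the norm stays between $\frac12(1-2d)^2$ and $(1+2d)^2+d^2$. These trajectories therefore lie in the shell $\{\frac12\leq\|z\|\leq1+3d\}$. Let $H$ be the product of $G$ with a smooth function of $\|z\|^2$ which equals one on a neighborhood of this shell and vanishes outside $\{\frac14<\|z\|<1+4d\}$. Then $H$ is elementary and $\phi_H^1=\varphi$ on $S$.

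Finally, let $\sqrt{1-d^2}<\vartheta<1$. The set $(\phi_H^1)^{-1}(\HH\setminus B_\vartheta)$ is connected and unbounded, and by \eqref{e:sphere} it does not meet $S$. Hence it does not meet $B_1$, which means that $\phi_H^1(B_1)\subset B_\vartheta$.
\end{proof}

\section{Construction of the polynomial map}

We call a real polynomial $K$ on $\HH$ a \emph{shear Hamiltonian} if $X_K$ is constant on each line $t\mapsto z+tX_K(z)$. Its flow is then $\phi_K^t=\id+tX_K$, so it consists of polynomial symplectomorphisms with polynomial inverses. In finite dimensions, approximation by compositions of shears was studied by Turaev \cite{tur03}; see also \cite{bt22}. We need it uniformly on a Hilbert ball, and we obtain it by averaging over many spare copies of the space.

\begin{lem}
\label{l:shears}
Let $H:\HH\to\R$ be elementary and $\rho,\delta>0$. There is a finite sum $K$ of shear Hamiltonians such that $\|X_H-X_K\|\leq\delta$ on $B_\rho$.
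\end{lem}

\begin{proof}
Write $H=f\circ P$ with $P:\HH\to\R^k$ polynomial. Both $P$ and $dP$ are bounded on $B_\rho$, and $f$ is a $C^1$-limit of polynomials on compact sets. So we may assume that $H$ is a polynomial, of degree at most $n$ for some $n\geq1$.

Split $\HH$ into $n+1$ infinite dimensional summands and expand $H$ by multilinearity. Each of the finitely many resulting terms is independent of at least one summand. It suffices to treat one such term. Splitting the unused summand further, we write $\HH=\HH_0\oplus\HH_1\oplus\dots\oplus\HH_m$, where each $\HH_j$ is identified with $\ell^2(\N,\C)$ and
\[
H(y_0,\dots,y_m)=Q(y_0).
\]
Here $m$ is arbitrary and the polynomial $Q$ does not depend on $m$. For $1\leq j\leq m$ set
\[
K_j:=\frac1m\,Q(y_0+\bar y_j).
\]
The nonzero components of $X_{K_j}$ are
\[
\dot y_0=\frac im\,\nabla Q(y_0+\bar y_j),\qquad\dot y_j=\frac im\,\overline{\nabla Q(y_0+\bar y_j)}.
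\]
Moving in this direction does not change $y_0+\bar y_j$, so $K_j$ is a shear Hamiltonian.

Let $K:=\sum_jK_j$, and let $C$ bound both $\nabla Q$ and its Lipschitz constant on the ball of radius $2\rho$. On $B_\rho$, the $\HH_0$-component of $X_K-X_H$ has norm at most $\frac Cm\sum_{j\geq1}\|y_j\|\leq C\rho/\sqrt m$. The other $m$ components are mutually orthogonal and have norm at most $C/m$. Hence $\|X_K-X_H\|\leq C(\rho+1)/\sqrt m$, which is as small as we wish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:poly}]
By statement $(*)$ in Section \ref{s:setting}, there is an elementary $H$, vanishing outside $B_{2R}$, with $\phi_H^1(B_R)\subset B_{r/2}$. Let $L$ be a Lipschitz constant of $X_H$ on $[0,1]\times\HH$. Put $\rho:=2R+1$, and choose $\delta>0$ and $N\in\N$ with
\[
3\delta e^L<\min\{1,r/2\},\qquad L/N\leq\delta.
\]
For $0\leq j<N$, apply Lemma \ref{l:shears} to $H_{j/N}$ to get a finite sum $K^j$ of shear Hamiltonians. Given $n\in\N$, let $s:=1/(nN)$, and let $\Lambda_j$ be the composition of the time-$s$ maps of the summands of $K^j$. Then $\Lambda_j=\id+sX_{K^j}+O(s^2)$ as $n\to\infty$, uniformly on $B_\rho$.

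The flow map of $H$ from time $t$ to time $t+s$ equals $\id+sX_{H_t}+O(s^2)$ uniformly, and has Lipschitz constant at most $e^{Ls}$. If $n$ is large and $[t,t+s]\subset[\frac jN,\frac{j+1}N]$, it therefore differs from $\Lambda_j$ by at most $3\delta s$ on $B_\rho$. Set
\[
\varphi:=(\Lambda_{N-1})^n\circ\dots\circ(\Lambda_0)^n.
\]
This is a polynomial symplectomorphism with polynomial inverse. For $z\in B_R$, let $\epsilon_k$ be the distance between $\phi_H^{ks}(z)\in B_{2R}$ and the image of $z$ under the first $k$ of the $nN$ factors of $\varphi$. As long as $\epsilon_k<1$, both points lie in $B_\rho$, and
\[
\epsilon_{k+1}\leq e^{Ls}\epsilon_k+3\delta s.
\]
By induction, $\epsilon_k\leq3\delta ks\,e^{Lks}<\min\{1,r/2\}$ for all $k\leq nN$. Hence $\varphi(z)\in B_r$.
\end{proof}

\section{Construction of a non-symplectic limit}

We now prove Theorem \ref{t:c0}. Write $\HH=\C^2\oplus\HH'$, and denote the point $(q+ip,w)$ by $(q,p,w)$, where $q,p\in\R^2$ and $w\in\HH'$. The limit will be the linear automorphism
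\[
A(q_1,q_2,p_1,p_2,w):=(q_1,q_2,p_1+q_2,p_2,w),
\]
which changes $\omega_0$ by a nonzero multiple of $dq_1\wedge dq_2$.

We use Hamiltonians $G(q,w)$ which do not depend on $p$. Their flows fix $q$ and satisfy $\dot p=\nabla_qG$ and $\dot w=i\nabla_wG$. Throughout, we only follow points with $|q_2|\leq1$. Fix $\epsilon\in(0,\frac12)$ and a smooth function $g:\R\to[0,1]$ which equals $1$ on $(-\infty,\epsilon]$, equals $0$ on $[2\epsilon,\infty)$, and is strictly decreasing in between.

\begin{lem}
\label{l:block}
Let $X$ be an infinite dimensional subspace of $\HH'$, let $\beta:\R\to[0,1]$ be smooth and periodic, and let $\delta>0$. There is a finite composition of time-one maps of Hamiltonians $G(q,w)$ on $\C^2\oplus X$, all of whose derivatives are bounded on bounded sets, with the following properties:
\begin{enumerate}[(a)]
\item each $G$ vanishes where $\|w\|\geq2\epsilon$ or $\beta(q_1)=0$; in particular, the composition moves $w$ by at most $4\epsilon$, and fixes $w$ if $\beta(q_1)=0$;
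\item the composition adds $\bigl(q_2\,\beta(q_1)^2g(\|w\|),0\bigr)$ to $p$, up to an error of norm at most $\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
In this proof balls are taken in $X$. Fix an integer $n\geq22/\delta$, a vector $e\in S(X)$, and a smooth function $\chi:X\to[0,1]$ of $\|w\|^2$ which equals $1$ on $B_3$ and $0$ outside $B_4$. For $\mu\geq\max\{n,4/\epsilon\}$ set
\[
\zeta(q):=\beta(q_1)\Bigl(\cos\frac{2\mu^2q_1}{n}+iq_2\sin\frac{2\mu^2q_1}{n}\Bigr)e,\qquad G(q,w):=\mu^{-2}\chi(\mu w)\,\omega_0(\zeta(q),\mu w).
\]
If $\mu$ is large enough, then
\[
\|\zeta\|\leq1,\qquad\|\partial_{q_1}\zeta\|\leq\frac{3\mu^2}{n},\qquad\|\partial_{q_2}\zeta\|\leq\frac{\mu^2}{n^2},\qquad\omega_0(\partial_{q_1}\zeta,\zeta)=\frac{2\mu^2}{n}\,q_2\beta^2.
\]
Since $\dot p_j=\mu^{-2}\chi(\mu w)\,\omega_0(\partial_{q_j}\zeta,\mu w)$, the map $\phi_G^1$ always changes $p$ by at most $16/n$. If $\|\mu w\|<1/n$, then the trajectory satisfies $\mu w(t)=\mu w+t\zeta(q)$ for $t\in[0,1]$. In this case $\phi_G^1$ adds $(q_2\beta^2/n,0)$ to $p$, with an error of at most $5/n^2$.

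Let $\epsilon=s_0<\dots<s_n=2\epsilon$ be such that $g(s_l)=1-l/n$. For $1\leq l\leq n$, Theorem \ref{t:main} gives a symplectomorphism $\varphi_l$ of $X$, with bounded derivatives, which is the identity outside $B_{s_l}$ and sends $B_{s_{l-1}}$ into $B_{1/(n\mu)}$. The Hamiltonian $G_l(q,w):=G(q,\varphi_l(w))$ vanishes where $\|w\|\geq s_l$ or $\beta(q_1)=0$, and its flow is conjugate to that of $G$ by $\id\times\varphi_l$. So the composition $\phi^1_{G_n}\circ\dots\circ\phi^1_{G_1}$ satisfies (a), and it satisfies (b) when $\|w\|\geq2\epsilon$.

If $\|w\|<2\epsilon$, let $k\geq1$ be the least index with $\|w\|<s_k$. The first $k-1$ factors do nothing, and the $k$-th changes $p$ by at most $16/n$. For $l>k$, the $l$-th factor receives a point with $w$-component in $B_{s_{l-1}}$, so it adds $(q_2\beta^2/n,0)$ to $p$ with an error of at most $5/n^2$. Since $|g(\|w\|)-\frac{n-k}n|\leq\frac1n$, the total error in (b) is at most $22/n\leq\delta$.
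\end{proof}

\begin{proof}[Proof of Theorem \ref{t:c0}]
Split $\HH'=X_1\oplus\dots\oplus X_m$ into $m\geq\epsilon^{-3}$ infinite dimensional subspaces, write $w=(w_1,\dots,w_m)$, and set $g_j:=g(\|w_j\|)$. Choose smooth $1$-periodic functions $\beta_1,\dots,\beta_m:\R\to[0,1]$, translates of one another, such that $\sum_j\beta_j^2=1$ and at most two of them are nonzero at each point. Each $\beta_j^2$ has mean $1/m$, so $1/m-\beta_j^2$ has a periodic primitive $\gamma_j$. Consider
\[
G_0(q,w):=\frac{q_2}{\kappa}\sum_j\gamma_j(\kappa q_1)\,g_j.
\]
Its time-one map preserves each $\|w_j\|$ and adds $q_2\sum_j\bigl(\frac1m-\beta_j(\kappa q_1)^2\bigr)g_j$ to $p_1$. We fix $\kappa$ so large that this map moves each of $p_2$ and $w$ by at most $\epsilon$.

Let $\Phi_j$ be given by Lemma \ref{l:block} for $X=X_j$, $\beta=\beta_j(\kappa\,\cdot)$, and $\delta=\epsilon/m$, extended by the identity on the other summands. The map $\varphi:=\Phi_m\circ\dots\circ\Phi_1\circ\phi^1_{G_0}$ adds
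\[
\Bigl(\frac{q_2}{m}\sum_jg_j,\ 0\Bigr)
\]
to $p$, with an error of at most $2\epsilon$. On $B_1$ there are at most $\epsilon^{-2}$ indices with $\|w_j\|>\epsilon$, so $|1-\frac1m\sum_jg_j|\leq\epsilon$. At each point, at most two of the maps $\Phi_j$ move $w$, so $\varphi$ moves $w$ by at most $9\epsilon$. Altogether,
\[
\|\varphi(z)-Az\|\leq12\epsilon\qquad\forall z\in B_1.
\]
Concatenate the finitely many Hamiltonians involved. Along the trajectories starting in $B_1$, the variables $q$ and $w$ are uniformly bounded, and hence so are $\dot p$ and $p$. After a cut-off outside a large ball, we may therefore assume that $\varphi$ is the time-one map of a regular Hamiltonian. For $\epsilon=k^{-2}$, $k\geq2$, the rescaled map $z\mapsto k\,\varphi(z/k)$ is within $12/k$ of $A$ on $B_k$. These maps form the required sequence.
\end{proof}

\begin{rem}
{\rm The form $A^*\omega_0-\omega_0$ has finite rank. We do not know whether the dilation $z\mapsto z/2$ is also a limit of time-one maps of regular Hamiltonians, uniformly on bounded sets.}
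\end{rem}

\end{document}
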